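\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Precise smoothing effect in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A solution of the Schr\"odinger equation with frequency $\lambda$ crosses a bounded region in a time of order $1/\lambda$. Integration in time turns this into a gain of half a derivative, the smoothing effect \cite{CS}, which persists outside a smooth non-trapping obstacle \cite{BGT}. Ivanovici \cite{I07} asked how much more is gained when the region shrinks as $\lambda$ grows. She found an extra factor $\lambda^{-\alpha/4}$ in the layer of width $\lambda^{-\alpha}$, $\alpha<2/3$, around a ball, and deduced Strichartz estimates and a nonlinear existence theorem. This program was carried further for smooth strictly convex obstacles in \cite{Bl,I10} and for smooth non-trapping ones in \cite{IP,BSS}. The tool of \cite{IP} is a smoothing effect in $L^5_xL^2_t$, which measures the gain on every small set and comes from the spectral cluster bounds of Smith and Sogge \cite{SS07}.

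These results depend on a description of the waves near the boundary. No such description is available for a Lipschitz boundary, which may be rough at the scale of the wavelength. We show that the bounds of \cite{SS07} hold nevertheless, with the same exponents, and that these exponents are then optimal in dimension $n\le4$. Let $\Delta_D$ be the Dirichlet Laplacian, and set
\[
\delta(q)=n\Big(\frac12-\frac1q\Big)-\frac12,\qquad q_n=\max\Big(\frac{2(n+2)}{n-1},4\Big).
\]
Thus $q_2=8$, $q_3=5$ and $q_n=4$ for $n\ge4$. We begin with exterior domains.

\begin{thm}[Smoothing effect]\label{thm1}
Let $n\ge3$ and $\Omega=\R^n\setminus\Theta$, where $\Theta$ is compact and star-shaped with respect to every point of some ball. Let $q_n\le q<\infty$ and $\psi\in C_0^\infty((0,\infty))$. The following estimates hold globally in time, for all $\lambda>0$.
\begin{itemize}
\item If $v(t)=\int_0^te^{i(t-s)\Delta_D}\psi(-\Delta_D/\lambda^2)G(s)\,ds$, then
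\begin{equation}\label{inh}
\|v\|_{L^q_xL^2_t}\le C\lambda^{2\delta(q)-1}\|G\|_{L^{q'}_xL^2_t}.
\end{equation}
\item For $u_0\in L^2(\Omega)$,
\begin{equation}\label{hom}
\|e^{it\Delta_D}\psi(-\Delta_D/\lambda^2)u_0\|_{L^q_xL^2_t}\le C\lambda^{\delta(q)-\frac12}\|u_0\|_{L^2}.
\end{equation}
\end{itemize}
Moreover, the scale invariant Strichartz estimate holds:
\begin{equation}\label{str}
\|e^{it\Delta_D}u_0\|_{L^q(\R\times\Omega)}\le C\|(-\Delta_D)^{s/2}u_0\|_{L^2},\qquad s=\frac n2-\frac{n+2}q.
\end{equation}
For $n=3,4$ there is such an obstacle for which \eqref{hom} fails whenever $2\le q<q_n$.
\end{thm}

For $n=3$, \eqref{hom} bounds the $L^2$ norm on $\R\times D$ by $\lambda^{-1/10}|D|^{3/10}$, for every measurable set $D$. This improves on the usual $\lambda^{-1/2}$ when $|D|\ll\lambda^{-4/3}$. Our example shows that there may be no improvement when $|D|\simeq\lambda^{-4/3}$. On the time scale $1/\lambda$ no condition of shape is needed. In stationary form this is our main result, where $\Pi_\lambda=\mathbf 1_{[\lambda,\lambda+1]}(\sqrt{-\Delta_D})$.

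\begin{thm}[Spectral clusters]\label{thm2}
Let $n\ge2$, and let $\Omega$ be either
\begin{itemize}
\item[(a)] an open subset of $\R^n$ with compact Lipschitz boundary, or
\item[(b)] an open subset with Lipschitz, possibly empty, boundary of a closed $n$-manifold carrying a Lipschitz metric.
\end{itemize}
Then for $\lambda\ge1$
\begin{equation}\label{clu}
\|\Pi_\lambda\|_{L^2\to L^q}\le C\lambda^{\delta(q)},\qquad q_n\le q\le\infty.
\end{equation}
If $n\le4$, we also have
\begin{equation}\label{clu2}
\|\Pi_\lambda\|_{L^2\to L^q}\le C\lambda^{\frac23(n-1)(\frac12-\frac1q)},\qquad 2\le q\le q_n.
\end{equation}
Both exponents are attained by eigenfunctions of convex bodies.
\end{thm}

\begin{rmq}
The exponent $\delta(q)$ is Sogge's \cite{So}. For smooth metrics and smooth boundaries, \eqref{clu} is the theorem of \cite{SS07}. For Lipschitz domains we know of no earlier bound of this kind; plane polygons are treated in \cite{BFM}. Theorem \ref{thm2} is also new without boundary. For Lipschitz metrics, the examples of \cite{SS94} show that $q\ge2(n+2)/(n-1)$ is necessary in \eqref{clu}. Smith \cite{Sm} obtained the sharp bounds for $q\le2(n+1)/(n-1)$ and $q=\infty$. Koch, Smith and Tataru \cite{KST} proved \eqref{clu} for $q>8$ when $n=2$, with a logarithmic loss for $6<q\le8$, and for $q>(6n-2)/(n-1)$ when $n\ge3$. We close the remaining gap for $n=2,3,4$. For $n\ge5$ we do not reach the range $2(n+2)/(n-1)\le q<4$.
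\end{rmq}

We give two applications to energy critical equations in dimension three. The first extends the small data theory of \cite{IP} to rough obstacles. Here $\dot H^1_0(\Omega)$ is the completion of $C_0^\infty(\Omega)$ for the norm $\|\nabla u\|_{L^2}$.

\begin{thm}\label{thm3}
Let $\Omega\subset\R^3$ be as in Theorem \ref{thm1}. For small $u_0\in\dot H_0^1(\Omega)$, the equation $(i\partial_t+\Delta_D)u=\pm|u|^4u$ has a solution $u\in C(\R,\dot H^1_0)$ with $u(0)=u_0$, unique in a small ball of the space $X$ of Section \ref{secnls}. This solution scatters as $t\to\pm\infty$.
\end{thm}

The second concerns large data and arbitrary geometry. For smooth domains it is the theorem of Burq, Lebeau and Planchon \cite{BLP}.

\begin{thm}[Global existence]\label{thm4}
Let $\Omega\subset\R^3$ be any bounded or exterior Lipschitz domain. For all real $(u_0,u_1)\in H_0^1(\Omega)\times L^2(\Omega)$, the problem
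\begin{equation}\label{nlw}
(\partial_t^2-\Delta_D)u+u^5=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
has a unique solution in $C(\R,H^1_0)\cap C^1(\R,L^2)\cap L^5_{loc}(\R,L^{10})$.
\end{thm}

We use no parametrix. The boundary enters only through the total force which it exerts on the wave, and this is controlled by a form of the Rellich--Ne\v cas identity \cite{Ne}. We then pair the stress tensor of the wave with itself, using the curvature tensor of a convex function as kernel. This is a stationary counterpart of the interaction Morawetz inequality \cite{CKSTT} and of the bilinear virial identities of Planchon and Vega \cite{PV}. It was also suggested by Serre's work on positive tensors with bounded divergence \cite{Se}.

Section \ref{sechelm} contains the basic estimate for the Helmholtz equation. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec1} and \ref{sec2}, and their optimality in Section \ref{secopt}. Section \ref{secapp} is devoted to the nonlinear equations.

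\section{Estimates for the Helmholtz equation}\label{sechelm}
\subsection{Preliminaries}
Functions on $\Omega$ are extended by zero to $\R^n$. We write $\|\cdot\|_p$ for the $L^p$ norm, or for the total mass of a measure if $p=1$. Repeated indices are summed, $(\Div S)^j=\partial_iS^{ij}$, and $M:N=M^{ij}N^{ij}$. Let $G_t$ be the heat kernel of $\R^n$. On every open set $\Omega\subset\R^n$ we have $|e^{t\Delta_D}h|\le G_t*|h|$, and (see \cite{IMT})
\begin{equation}\label{bern}
\|\psi(-\Delta_D/\lambda^2)\|_{L^p\to L^q}\lesssim\lambda^{n(\frac1p-\frac1q)},\qquad 1\le p\le q\le\infty,\quad\lambda>0,
\end{equation}
uniformly for $\psi$ in bounded subsets of $C_0^\infty(\R)$.

Fix a nonzero Schwartz function $\varphi_0$ with Fourier support in $|\xi|\le1/2$, and put $\varphi=|\varphi_0|^2*\langle x\rangle^{-n-2}$ and $\varphi_\lambda=\lambda^n\varphi(\lambda\,\cdot)$. Then $\hat\varphi$ is supported in the unit ball, $\varphi\gtrsim\langle x\rangle^{-n-2}$, and all derivatives of $\varphi$ are $O(\langle x\rangle^{-n-2})$. By Cauchy--Schwarz,
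\begin{equation}\label{heat}
|e^{\Delta_D/\lambda^2}u|^2\lesssim\varphi_\lambda*|u|^2.
\end{equation}

\subsection{The force exerted by the boundary}
Let $u\in H^1_0(\Omega)$ with $\Delta_Du\in L^2(\Omega)$. Put $f=(\Delta_D+\lambda^2)u$, $\rho_0=|u|^2$ and $S_0=\Re(\nabla u\otimes\nabla\bar u)$, and define a vector valued distribution on $\R^n$ by
\[
m=\Div S_0-\tfrac12\nabla|\nabla u|^2-\Re(\Delta_Du\,\nabla\bar u).
\]
Testing the equation against the product of $\bar u$ and a smooth function gives the first of the following identities on $\R^n$. The second follows from it.
\begin{equation}\label{id0}
\begin{split}
\tr S_0&=\lambda^2\rho_0+\tfrac12\Delta\rho_0-\Re(f\bar u),\\
\Div S_0&=\tfrac14\nabla\Delta\rho_0-\tfrac12\nabla\Re(f\bar u)+\Re(f\nabla\bar u)+m.
\end{split}
\end{equation}
When $m$ is a finite measure we set
\[
A_\lambda(u)=\|m\|_1+\|f\nabla\bar u\|_1+\lambda\|f\bar u\|_1.
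\]

\begin{lemma}\label{sign}
Let $Z\in C_0^\infty(\R^n,\R^n)$ satisfy $x+tZ(x)\in\Omega$ for all $x\in\Omega$ and all small $t>0$. Then $\langle m,Z\rangle\ge0$. In particular $m$ is supported in $\partial\Omega$.
\end{lemma}
\begin{proof}
The function $u$ minimizes $J(w)=\frac12\int|\nabla w|^2+\Re\int\Delta_Du\,\bar w$ on $H^1_0(\Omega)$. For small $t>0$, $u_t=u\circ(\mathrm{id}+tZ)^{-1}$ belongs to $H^1_0(\Omega)$. Changing variables in the first integral, we find
\[
0\le\frac{d}{dt}J(u_t)\Big|_{t=0}=\int\big(\tfrac12|\nabla u|^2\dv Z-\nabla Z:S_0\big)-\Re\int\Delta_Du\,Z\cdot\nabla\bar u=\langle m,Z\rangle.
\]
If $Z$ is supported away from $\partial\Omega$, this applies to both $Z$ and $-Z$.
\end{proof}

\begin{lemma}\label{force}
{\rm(i)} If $\partial\Omega$ is compact and Lipschitz, then $A_\lambda(u)\lesssim\lambda^2\|u\|_2^2+\|f\|_2^2$ for $\lambda\ge1$.

{\rm(ii)} If $\Omega$ is as in Theorem \ref{thm1}, with the ball centered at $0$, then for all $\lambda>0$
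\[
A_\lambda(u)\lesssim\int|f|\Big(|\nabla u|+\lambda|u|+\frac{|u|}{|x|}\Big)dx.
\]
\end{lemma}
\begin{proof}
(i) Near a boundary point, $\Omega$ lies above a Lipschitz graph in some direction $e$. Lemma \ref{sign} applies to $\chi\,(e+\omega)$ for every cutoff $\chi\ge0$ supported there and every vector $\omega$ with $|\omega|\le c$. So $(e+\omega)\cdot m$ is a positive measure for all such $\omega$. Hence $m$ is a measure and $|m|\lesssim e\cdot m$. A partition of unity gives a fixed field $Z_0\in C_0^\infty$ with $|m|\lesssim Z_0\cdot m$. Inserting $\Delta_Du=f-\lambda^2u$ in $\langle m,Z_0\rangle$ and integrating the $\lambda^2$ term by parts, we obtain
\[
\|m\|_1\lesssim\|\nabla u\|_2^2+\lambda^2\|u\|_2^2+\|f\|_2\|\nabla u\|_2.
\]
It remains to use $\|\nabla u\|_2^2\le\lambda^2\|u\|_2^2+\|u\|_2\|f\|_2$.

(ii) Lemma \ref{sign} applies to $\chi\,(x-p)$ for all $p$ in the ball, so that $|m|\lesssim\frac{x}{|x|}\cdot m$ on $\partial\Omega$. Since $u=0$ near the origin, we may test \eqref{id0} against $\nabla|x|$, as in Morawetz's identity:
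\[
\int\frac x{|x|}\cdot m=-\int\nabla^2|x|:S_0+\frac14\int\rho_0\,\Delta^2|x|-\Re\int f\Big(\frac{x}{|x|}\cdot\nabla\bar u+\frac{n-1}{2|x|}\bar u\Big).
\]
The first two terms on the right are nonpositive, because $n\ge3$.
\end{proof}

\subsection{A bilinear virial identity}
\begin{prop}\label{main}
For $n\ge2$, $\lambda>0$ and $q_n\le q\le\infty$,
\[
\|\varphi_\lambda*|u|^2\|_{q/2}\le C_n\lambda^{2\delta(q)-2}A_\lambda(u).
\]
\end{prop}
\begin{proof}
By scaling and homogeneity we may assume $\lambda=1$ and $A_1(u)\le1$. Put $\rho=\varphi*\rho_0\ge0$ and $S=\varphi*S_0$, a positive semidefinite matrix. Then $\hat\rho$ is supported in the unit ball, and \eqref{id0} gives
\begin{equation}\label{id}
\Div S=\tfrac14\nabla\Delta\rho+F,\qquad\tr S=\rho+\tfrac12\Delta\rho+E,\qquad\|F\|_1+\|E\|_1\lesssim1.
\end{equation}
These functions are smooth with integrable derivatives, which justifies the integrations by parts below. We must show that $\|\rho\|_{q/2}\lesssim1$.

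\medskip\noindent\emph{Step 1: linear estimates.} Fix $y\in\R^n$ and $\ell\ge1$. Let $b=(\ell^2+|x-y|^2)^{1/2}$ and $w=\ell^2b^{-3}\le1$. Then $|\nabla b|\le1$, $\nabla^2b\ge wI$, and $|\Delta^2b|+|\Delta w|\lesssim\ell^{-2}w$. By \eqref{id},
\[
(1-C\ell^{-2})\int w\rho-C\le\int w\tr S\le\int\nabla^2b:S=\frac14\int\rho\,\Delta^2b-\int\nabla b\cdot F\le C\ell^{-2}\int w\rho+C.
\]
Hence $\int w\rho\lesssim1$ for large $\ell$, and then for all $\ell\ge1$, since the weights are comparable when $\ell$ is bounded. Writing $a(z)=\langle z\rangle$, we conclude that uniformly in $y$ and $\ell\ge1$
\begin{equation}\label{lin}
\int_{B(y,\ell)}\rho\lesssim\ell,\qquad\int a^{-2}(x-y)\rho(x)\,dx\lesssim1,\qquad\int\nabla^2a(x-y):S(x)\,dx\lesssim1.
\end{equation}
The second bound follows from the first by dyadic summation.

\medskip\noindent\emph{Step 2: the bilinear form.} Let subscripts on $a$ denote derivatives, and set
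\begin{equation}\label{curv}
R_{ijkl}=a_{ij}a_{kl}-a_{il}a_{kj}=\partial_i(a_ja_{kl})-\partial_k(a_ja_{il}).
\end{equation}
For symmetric tensors $M,N$ define the symmetric bilinear form
\[
B(M,N)=\iint R_{ijkl}(x-y)M^{ij}(x)N^{kl}(y)\,dx\,dy.
\]
With $H=\nabla^2a(x-y)\ge0$, the integrand is $\tr(HM)\tr(HN)-\tr(HMHN)$. This is nonnegative when $M,N\ge0$, so $B(S,S)\ge0$.

Let $Q=\frac14\nabla^2\rho$ and $T=S-Q$. Then $\Div T=F$, and \eqref{curv} gives
\begin{equation}\label{BTT}
B(T,T)=-\iint a_ja_{kl}\,F^j(x)T^{kl}(y)-\iint a_ja_{il}\,T^{ij}(x)F^l(y),
\end{equation}
the kernels being evaluated at $x-y$. Uniformly in $x$ and $j$ we have
\begin{equation}\label{sup}
\Big|\int(a_ja_{kl})(x-y)\,T^{kl}(y)\,dy\Big|\lesssim1.
\end{equation}
Indeed, the part due to $S$ is bounded by the last integral in \eqref{lin}. In the part due to $Q$ we integrate by parts twice and obtain a kernel $O(a^{-3})$ against $\rho$. Next, $a_ja_{il}=\partial_i(a_ja_l)-a_la_{ij}$, so for fixed $y$
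\begin{equation}\label{sup2}
\int a_ja_{il}\,T^{ij}dx=-\int a_ja_l\,F^jdx-\int a_la_{ij}\,T^{ij}dx=O(1),
\end{equation}
by \eqref{sup}. Therefore $B(T,T)=O(1)$.

\medskip\noindent\emph{Step 3: the terms containing $Q$.} We claim that
\begin{equation}\label{W}
W_{kl}:=\partial_i\partial_jR_{ijkl}=\frac{\delta_{kl}\Delta\sigma-\partial_k\partial_l\sigma}{n-1},\qquad\sigma=\frac{(\Delta a)^2-|\nabla^2a|^2}{2}.
\end{equation}
The tensor $W$ is symmetric. It is divergence free, since $R$ is antisymmetric in $(i,k)$. Also $\partial_jR_{ijkk}=\Delta a\,\partial_i\Delta a-a_{jk}a_{ijk}=\partial_i\sigma$, so $\tr W=\Delta\sigma$. Thus the difference of the two sides of \eqref{W} is a smooth, symmetric, $O(n)$-equivariant tensor with zero trace and divergence. It has the form $\beta(|z|)(I-n\,z\otimes z/|z|^2)$, and the divergence condition gives $\beta=c|z|^{-n}$. Smoothness forces $c=0$.

By \eqref{W},
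\[
B(Q,N)=\frac1{4(n-1)}\int(\sigma*\rho)\,(\Delta\tr N-\dv\Div N).
\]
This vanishes for $N=Q$. For $N=S$, \eqref{id} shows that the last factor equals
\[
\Delta\rho+\tfrac14\Delta^2\rho+\Delta E-\dv F.
\]
The eigenvalues of $\nabla^2a$ are $a^{-1}$, with multiplicity $n-1$, and $a^{-3}$. Hence
\[
\sigma=\tfrac12(n-1)(n-2)a^{-2}+(n-1)a^{-4}.
\]
By \eqref{lin}, $\nabla\sigma*\rho$ and $\Delta\sigma*\rho$ are bounded, so $E$ and $F$ contribute $O(1)$. We arrive at
\begin{equation}\label{vir}
B(S,S)+\frac1{2(n-1)}\iint K(x-y)\rho(x)\rho(y)=O(1),\qquad K=-\big(\Delta+\tfrac14\Delta^2\big)\sigma.
\end{equation}
Writing $a^{-2}$ and $a^{-4}$ as superpositions of Gaussians, we get
\begin{equation}\label{Khat}
\hat K(\xi)=(n-1)|\xi|^2\Big(1-\frac{|\xi|^2}4\Big)\int_0^\infty\Big(\frac{n-2}2+r\Big)\Big(\frac\pi r\Big)^{n/2}e^{-r-|\xi|^2/4r}\,dr.
\end{equation}
Thus $\hat K(\xi)\simeq|\xi|^{4-n}$ for $|\xi|\le1$. Since $B(S,S)\ge0$,
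\begin{equation}\label{sob}
\int|\xi|^{4-n}|\hat\rho(\xi)|^2d\xi\lesssim1.
\end{equation}

\noindent\emph{Step 4: conclusion.} Let $\chi\in C_0^\infty(B(0,1))$ equal $1$ on $B(0,1/2)$. The first bound in \eqref{lin} and the support of $\hat\rho$ give $\|\rho\|_\infty\lesssim1$ and
\[
\|\chi(D/\kappa)\rho\|_\infty\lesssim\kappa^{n-1},\qquad\kappa>0.
\]
If $n\ge4$, then \eqref{sob} gives $\|\rho\|_2\lesssim1$, and we are done. If $n=2,3$, let $p=q_n/2>2$, so that $(n-1)(p-2)=4-n$. We argue as for the refined Sobolev inequalities \cite{GMO}. Given $\alpha>0$, take $\kappa=c\alpha^{1/(n-1)}$ with $c$ so small that $|\chi(D/\kappa)\rho|\le\alpha/2$. Then
\[
|\{\rho>\alpha\}|\lesssim\alpha^{-2}\int_{|\xi|\ge\kappa/2}|\hat\rho|^2d\xi.
\]
Integrating against $\alpha^{p-1}d\alpha$ gives $\|\rho\|_p^p\lesssim\int|\xi|^{(n-1)(p-2)}|\hat\rho|^2\lesssim1$. Larger exponents follow by interpolation with $L^\infty$.
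\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec1}
\subsection{Resolvent estimate}
Write $\Psi_\lambda=\psi(-\Delta_D/\lambda^2)$.
\begin{prop}\label{res}
Under the assumptions of Theorem \ref{thm1}, for $z\in\mathbb C\setminus\R$,
\[
\|\Psi_\lambda(\Delta_D+z)^{-1}\|_{L^{q'}\to L^q}\lesssim\frac{\lambda^{2\delta(q)+1}}{\lambda^2+|z|}.
\]
\end{prop}
\begin{proof}
If $z/\lambda^2$ stays away from the support of $\psi$, this follows from \eqref{bern}. So let $z=\mu^2+i\epsilon$ with $\mu\simeq\lambda$ and $|\epsilon|\lesssim\lambda^2$. Let $h\in L^2\cap L^{q'}$ and $u=\Psi_\lambda(\Delta_D+z)^{-1}h$. Then $u\in L^q$, and $f=(\Delta_D+\mu^2)u=\Psi_\lambda h-i\epsilon u$. We show that
\begin{equation}\label{Amu}
A_\mu(u)\lesssim\lambda\|h\|_{q'}\|u\|_q,
\end{equation}
using Lemma \ref{force}(ii). Pairing the equation with $u$ gives $|\epsilon|\|u\|_2^2\lesssim\|h\|_{q'}\|u\|_q$. Since $\|u/|x|\|_2\lesssim\|\nabla u\|_2\lesssim\lambda\|u\|_2$, this handles the term $\epsilon u$.

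For the other term, $|\Psi_\lambda h|\le\Gamma*|h_1|$, where $\Gamma=G_{\lambda^{-2}}$ and $h_1=e^{-\Delta_D/\lambda^2}\Psi_\lambda h$. By \eqref{bern}, $\|h_1\|_{q'}\lesssim\|h\|_{q'}$. It therefore suffices to check that
\[
\big\|\Gamma*\big(|\nabla u|+\lambda|u|+|u|/|x|\big)\big\|_q\lesssim\lambda\|u\|_q.
\]
For the last summand use Cauchy--Schwarz and $\Gamma*|x|^{-2}\lesssim\lambda^2$. For the first, use
\[
(\Gamma*|\nabla u|)^2\le\Gamma*|\nabla u|^2\le\tfrac12|\Delta\Gamma|*|u|^2+\Gamma*|u\Delta_Du|
\]
and $\|\Delta_Du\|_q\lesssim\lambda^2\|u\|_q$. This proves \eqref{Amu}. Now \eqref{bern}, \eqref{heat} and Proposition \ref{main} give
\[
\|u\|_q^2\lesssim\|e^{\Delta_D/\mu^2}u\|_q^2\lesssim\lambda^{2\delta(q)-1}\|h\|_{q'}\|u\|_q.\qedhere
\]
\end{proof}

\subsection{Smoothing effect}
Let $G\in L^2(\R\times\Omega)$ have compact support in time, and set
\[
v_\epsilon(t)=\int_{-\infty}^te^{(t-s)(i\Delta_D-\epsilon)}\Psi_\lambda G(s)\,ds,\qquad\epsilon>0.
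\]
Its Fourier transform in time is $i\Psi_\lambda(\Delta_D-\tau+i\epsilon)^{-1}\hat G(\tau)$. Since $q'\le2\le q$, the theorems of Plancherel and Minkowski give
\begin{equation}\label{plan}
\|v_\epsilon\|_{L^q_xL^2_t}\lesssim\|\hat v_\epsilon\|_{L^2_\tau L^q_x}\lesssim\lambda^{2\delta(q)-1}\|\hat G\|_{L^2_\tau L^{q'}_x}\lesssim\lambda^{2\delta(q)-1}\|G\|_{L^{q'}_xL^2_t}.
\end{equation}
Let $\epsilon\to0$. The same bound holds for the integral over $s>t$. Applying these two bounds to $\mathbf 1_{\pm s>0}G$ gives \eqref{inh}. Adding them, with $|\psi|^2$ in place of $\psi$, gives \eqref{hom} by the $TT^*$ argument.

For fixed $x$, the dyadic spectral pieces of $e^{it\Delta_D}u_0$ have time frequencies $|\tau|\simeq\lambda^2$, and so are almost orthogonal in $L^2_t$. Hence \eqref{hom} yields, for $\theta\in\R$,
\begin{equation}\label{frac}
\big\||D_t|^\theta e^{it\Delta_D}u_0\big\|_{L^q_xL^2_t}\lesssim\|(-\Delta_D)^{\theta+\frac{\delta(q)}2-\frac14}u_0\|_2.
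\end{equation}
Taking $\theta=\frac12-\frac1q$ and using the Sobolev embedding in time, we obtain \eqref{str}.

\section{Proof of Theorem \ref{thm2}}\label{sec2}
Estimate \eqref{clu2} follows from \eqref{clu} by interpolation with $q=2$, since $\delta(q_n)=\frac23(n-1)(\frac12-\frac1{q_n})$ for $n\le4$. We prove \eqref{clu}. Let $\|h\|_2=1$ and $\tilde h=e^{-\Delta_D/\lambda^2}\Pi_\lambda h$. Then $\|\tilde h\|_2\lesssim1$ and $\|(\Delta_D+\lambda^2)\tilde h\|_2\lesssim\lambda$.

\subsection{Euclidean domains}
Lemma \ref{force}(i) gives $A_\lambda(\tilde h)\lesssim\lambda^2$. By \eqref{heat} and Proposition \ref{main},
\[
\|\Pi_\lambda h\|_q^2\lesssim\|\varphi_\lambda*|\tilde h|^2\|_{q/2}\lesssim\lambda^{2\delta(q)}.
\]

\subsection{Lipschitz metrics}
Cover the manifold by finitely many charts in which the inverse metric $g=(g^{ij})$ satisfies $|g-I|\le\epsilon_0$, where $\epsilon_0$ is a small dimensional constant. Extend $g$ to a Lipschitz matrix on $\R^n$ with the same property. The Laplacian differs from $P=\partial_ig^{ij}\partial_j$ by a first order operator with bounded coefficients. Let $u$ be the product of $\tilde h$ and an element of a subordinate partition of unity, and let $f=(P+\lambda^2)u$ in $\Omega$. Then $\lambda\|u\|_2+\|\nabla u\|_2+\|f\|_2\lesssim\lambda$. The heat kernel has Gaussian upper bounds for $t\le1$ \cite{Da}, so it again suffices to prove $\|\varphi_\lambda*|u|^2\|_{q/2}\lesssim\lambda^{2\delta(q)}$.

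Use $\frac12\int g^{ij}\partial_iw\,\partial_j\bar w+\Re\int Pu\,\bar w$ as the functional in Lemma \ref{sign}. The proofs of that lemma and of Lemma \ref{force}(i) show that
\[
m_k=\partial_i\Re(g^{ij}\partial_ju\,\partial_k\bar u)-\tfrac12\partial_k(g^{ij}\partial_iu\,\partial_j\bar u)+\tfrac12(\partial_kg^{ij})\partial_iu\,\partial_j\bar u-\Re(Pu\,\partial_k\bar u)
\]
is a measure of mass $O(\lambda^2)$. Thus \eqref{id0} holds with $g^{ij}S_{0,ij}$ and $\partial_i(g^{ij}S_{0,jk})$ on the left, with $P\rho_0$ in place of $\Delta\rho_0$, and with one more term of mass $O(\lambda^2)$ in the second line.

Rescale to $\lambda=1$ and multiply $u$ by a constant so that the error terms have mass $O(1)$. With $\eta$ the inverse of the original frequency, we now have $|\nabla g|\lesssim\eta$ and $\|u\|_{H^1}^2\lesssim\eta^{-1}$. Let $\gamma=(\gamma^{ij})$ be a mollification of $g$ at unit scale, with inverse $(\gamma_{ij})$. Then $|\gamma-I|\le\epsilon_0$, while $\gamma-g$ and all derivatives of $\gamma$ are $O(\eta)$. Set
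\[
\rho=\varphi*\rho_0,\qquad S=\gamma(\varphi*S_0)\gamma,\qquad Q=\tfrac14\gamma(\nabla^2\rho)\gamma,\qquad T=S-Q,\qquad\Delta_\gamma=\gamma^{ij}\partial_i\partial_j.
\]
The functions $\rho,S,Q$ and their derivatives have $L^1$ norm $O(\eta^{-1})$. For $w\in L^1$, the function $\varphi*(gw)-\gamma(\varphi*w)$ and its derivatives have $L^1$ norm $O(\eta\|w\|_1)$. Therefore \eqref{id} is replaced by
\begin{equation}\label{idg}
\Div T=F,\qquad\gamma_{ij}S^{ij}=\rho+\tfrac12\Delta_\gamma\rho+E,\qquad\|F\|_1+\|E\|_1\lesssim1.
\end{equation}
We go through the proof of Proposition \ref{main}.

\medskip\noindent\emph{Step 1.} We use the same weights. A term in which a derivative falls on $\gamma$ is $O(\eta\|\rho\|_1)=O(1)$, and $\tr S\simeq\gamma_{ij}S^{ij}$. So \eqref{lin} holds.

\medskip\noindent\emph{Step 2.} Replace $a$ by $a^{\gamma(x)}(z)=(1+\gamma_{ij}(x)z^iz^j)^{1/2}$, where $z=x-y$ and subscripts still denote $z$ derivatives. We still have $B(S,S)\ge0$. With norms taken in the metric $\gamma_{ij}$,
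\[
\nabla^2a^\gamma(\zeta,\zeta)=(a^\gamma)^{-3}\big(|\zeta|^2+|z\wedge\zeta|^2\big).
\]
Hence $\nabla^2a^\gamma$ and its derivatives with respect to $\gamma$ are bounded, as quadratic forms, by $C\nabla^2\langle z\rangle$. It follows that \eqref{sup} holds. It holds with bound $O(\eta)$ if the kernel is differentiated in $x$ through $\gamma(x)$ only. That differentiated kernel is the only new term in \eqref{BTT}, and it contributes $O(\eta\|T\|_1)=O(1)$. The new terms in \eqref{sup2} are $O(\eta\|T\|_1+\eta\|\rho\|_1)$. So $B(T,T)=O(1)$.

\medskip\noindent\emph{Step 3.} By \eqref{lin}, a kernel of size $O(\eta\langle x-y\rangle^{-2})$ contributes $O(1)$ when paired with $\rho$ in one variable and with $\rho$, $S$ or $Q$ in the other. Since $R=O(\langle z\rangle^{-2})$ and $\nabla_z^2R=O(\langle z\rangle^{-4})$, we may ignore derivatives of $\gamma$ when moving the two derivatives in $Q$ onto $R$. We may then exchange $\gamma(x)$ and $\gamma(y)$, which differ by $O(\eta|z|)$. Put $\sigma^\gamma(z)=\sigma(\gamma^{-1/2}z)$. By \eqref{W} and a linear change of variables, for $N=S$ or $Q$, both $B(N,Q)$ and $B(Q,N)$ equal
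\[
\frac1{4(n-1)}\iint\big[(\gamma_{ij}\Delta_\gamma-\partial_i\partial_j)\sigma^\gamma\big]_{\gamma=\gamma(x)}(x-y)\,N^{ij}(x)\rho(y)+O(1).
\]
For $N=Q$ the two terms cancel up to $O(1)$, after integration by parts. For $N=S$ we use the trace identity of \eqref{idg} in the first term, and $\Div S=\Div Q+F$ in the second. This gives \eqref{vir} with $K$ replaced by $K^{\gamma(x)}$, where $K^\gamma(z)=K(\gamma^{-1/2}z)$.

It remains to deduce \eqref{sob}. By \eqref{Khat}, $\widehat{K^\gamma}(\xi)$ and all its derivatives in $\gamma$ are $O(|\xi|^{4-n})$ for $|\xi|\le1$ and $\gamma$ in a fixed neighborhood of $I$. Cutting off in $\gamma$ and expanding in a Fourier series, we write
\[
\widehat{K^{\gamma(x)}}(\xi)=\hat K(\xi)+\sum_\nu b_\nu(x)c_\nu(\xi),\qquad b_\nu(x)=e^{i\nu\cdot\gamma(x)}-e^{i\nu\cdot I},
\]
with $|c_\nu(\xi)|\le C_L\langle\nu\rangle^{-L}|\xi|^{4-n}$ for every $L$. Let $s=(4-n)/2$. We claim that
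\[
\|b_\nu\rho\|_{\dot H^s}\lesssim\langle\nu\rangle\big(\epsilon_0\|\rho\|_{\dot H^s}+1\big).
\]
We have $|b_\nu|\lesssim|\nu|\epsilon_0$ and $|\nabla b_\nu|\lesssim|\nu|\eta$. For $n=4$ the claim is clear. For $n\ge5$ it holds because $\rho\ge0$ and the $\dot H^s$ norm is given by the positive kernel $|z|^{-4}$. For $n=2,3$, note that $\|\rho\|_2^2\le\|\rho\|_\infty\|\rho\|_1\lesssim\eta^{-1}$. If $n=2$, apply the Leibniz rule. If $n=3$, use the double integral defining $\dot H^{1/2}$ and $\int\min(\eta^2|z|^2,1)|z|^{-4}dz\simeq\eta$.

Consequently $\|\rho\|_{\dot H^s}^2\lesssim1+\epsilon_0\|\rho\|_{\dot H^s}^2+\|\rho\|_{\dot H^s}$. This norm is finite, so \eqref{sob} follows for small $\epsilon_0$. Step 4 is unchanged, and the proof is complete.

\medskip\noindent\textbf{Neumann:} The double of a smooth compact manifold with boundary has a Lipschitz metric, so Theorem \ref{thm2} covers the Neumann condition on smooth boundaries. We do not treat that condition on Lipschitz boundaries.

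\section{Optimality}\label{secopt}
The normalized radial eigenfunctions of the unit ball have size $\lambda^{(n-1)/2}$ on $B(0,1/\lambda)$, so they saturate \eqref{clu}. For \eqref{clu2} consider the convex body
\[
\mathcal C=\{(x',x'')\in\R^2\times\R^{n-2}:\ |x'|+|x''|<1\}.
\]
Let $\phi_j$ be a normalized lowest Dirichlet eigenfunction among functions of the form $e^{ij\theta}w(|x'|,x'')$, where $\theta$ is the polar angle of $x'$, and let $\lambda^2$ be its eigenvalue. Taking for $w$ a bump of width $\simeq j^{-2/3}$ at distance $\simeq j^{-2/3}$ from the edge $|x'|=1$ gives $\lambda^2\le j^2+Cj^{4/3}$. On the other hand,
\[
\lambda^2\ge j^2\int|x'|^{-2}|\phi_j|^2\ge j^2+2j^2\int(1-|x'|)|\phi_j|^2.
\]
So $\lambda\simeq j$, and half of the mass of $\phi_j$ lies in $D_j=\{x\in\mathcal C:1-|x'|\le Cj^{-2/3}\}$. Since $|D_j|\simeq\lambda^{-2(n-1)/3}$, H\"older's inequality shows that $\phi_j$ saturates \eqref{clu2}.

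For Theorem \ref{thm1}, let $e_1$ be the first basis vector, and let $\Theta=\overline{B(2e_1,1+\epsilon)}\setminus\mathcal C$ with $\epsilon$ small. The removed points lie within $O(\sqrt\epsilon)$ of $e_1$. If a ray from $p\in B(2e_1,\epsilon)$ meets one of them, its direction is $-e_1+O(\sqrt\epsilon)$. Then $|x'|+|x''|$ decreases along the ray until it leaves the ball. So $\Theta$ is star-shaped with respect to all such $p$.

Let $\chi\in C_0^\infty(B(2e_1,1+\epsilon))$ equal $1$ near $e_1$, and put $u=\chi\phi_j$. Then $\|(\Delta_D+\lambda^2)u\|_2\lesssim\lambda$ in $\R^n\setminus\Theta$. Since $|\phi_j|$ is independent of $\theta$, $\|u\|_{L^2(D_j)}\gtrsim1$. If $\psi=1$ near $1$, the spectral theorem gives
\[
\|e^{it\Delta_D}\Psi_\lambda u-e^{-it\lambda^2}u\|_2\lesssim\lambda|t|+\lambda^{-1}.
\]
Integrating over $|t|\le c/\lambda$, we see that \eqref{hom} would imply $\lambda^{-1/2}\lesssim|D_j|^{\frac12-\frac1q}\lambda^{\delta(q)-\frac12}$. This forces $q\ge2(n+2)/(n-1)$.

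\section{Applications}\label{secapp}
In this section $n=3$, so that $q_n=5$ and $\delta(5)=2/5$.

\subsection{Proof of Theorem \ref{thm3}}\label{secnls}
As in \cite{IP}, we use norms in which time is integrated first:
\[
\|u\|_X=\big\||D_t|^{\frac{11}{20}}u\big\|_{L^5_xL^2_t}+\|u\|_{L^{20/3}_xL^{40}_t},\qquad\|G\|_Y=\big\||D_t|^{\frac9{20}}G\big\|_{L^{5/4}_xL^2_t}.
\]
By \eqref{frac} and $\dot H^{19/40}(\R)\subset L^{40}(\R)$, we have $\|e^{it\Delta_D}u_0\|_X\lesssim\|\nabla u_0\|_2$. Summing Proposition \ref{res} over dyadic $\lambda$, with the help of \eqref{bern}, gives
\[
\|(\Delta_D+z)^{-1}\|_{L^{5/4}\to L^5}\lesssim|z|^{-1/10},\qquad\|(\Delta_D+z)^{-1}\|_{L^{5/4}\to L^{20/3}}\lesssim|z|^{-1/40}.
\]
As in \eqref{plan}, the Duhamel integrals over $s<t$ and over $s>t$ therefore map $Y$ to $X$. Multiplication by the indicator of an interval is uniformly bounded on $\dot H^{9/20}(\R)$, so $G\mapsto\int_0^te^{i(t-s)\Delta_D}G(s)\,ds$ maps $Y$ to $X$ as well. By the dual of \eqref{frac} with $q=5$ and $\theta=-9/20$,
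\[
\Big\|\nabla\int_0^te^{-is\Delta_D}G(s)\,ds\Big\|_2\lesssim\|G\|_Y.
\]
By density, this integral is continuous in $t$ with values in $\dot H_0^1$, and has limits at $\pm\infty$.

The fractional Leibniz rule in time \cite{CW}, with exponents $\frac12=\frac25+\frac4{40}$, the embedding $\dot H^{11/20}(\R)\subset\dot W^{9/20,5/2}(\R)$, and H\"older's inequality in $x$ give
\[
\big\||u|^4u-|v|^4v\big\|_Y\lesssim(\|u\|_X+\|v\|_X)^4\|u-v\|_X.
\]
The theorem follows from the contraction principle in a small ball of $X$.

\subsection{Proof of Theorem \ref{thm4}}
We follow the scheme of \cite{BLP}, adapting the steps which use the smoothness of the boundary. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be a smooth dyadic partition of unity in $\sqrt{-\Delta_D}$, with $P_1$ containing the low frequencies. Set
\[
\|F\|_{\mathcal B}=\big\|\lambda^{7/10}\|P_\lambda F\|_{5/4}\big\|_{\ell^5_\lambda}.
\]

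\begin{lemma}\label{wave}
Let $(\partial_t^2-\Delta_D)u=F$ on an interval $I$ with $|I|\le1$, with data $(u_0,u_1)$ at its left end. Then
\[
\|u\|_{L^5(I,L^{10})}\lesssim\|u_0\|_{H^1}+\|u_1\|_2+\min\big(\|F\|_{L^1(I,L^2)},\|F\|_{L^{5/4}(I,\mathcal B)}\big).
\]
\end{lemma}
\begin{proof}
Let $\vartheta$ be a Schwartz function with $|\vartheta|\ge1$ on $I$ and $\hat\vartheta$ supported in $[-\frac12,\frac12]$. Let $v=\vartheta(t)e^{\pm it\sqrt{-\Delta_D}}P_\lambda h$, with $\lambda\ge2$. For each $\tau$, $\hat v(\tau)$ has spectrum in an interval of length one, and it vanishes unless $|\tau|\lesssim\lambda$. By \eqref{clu} and Minkowski's inequality, $\|v\|_{L^5_xL^2_t}\lesssim\lambda^{2/5}\|h\|_2$. Bernstein's inequality in time gives $\|v\|_{L^5_{t,x}}\lesssim\lambda^{7/10}\|h\|_2$. By duality and the Christ--Kiselev lemma \cite{CK},
\[
\lambda^{\frac3{10}}\|P_\lambda u\|_{L^5_{t,x}}\lesssim\lambda\|P_\lambda u_0\|_2+\|P_\lambda u_1\|_2+\min\big(\|P_\lambda F\|_{L^1L^2},\lambda^{\frac7{10}}\|P_\lambda F\|_{L^{5/4}_{t,x}}\big).
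\]
For $\lambda=1$ this follows from \eqref{bern}. Finally $\|w\|_{10}\lesssim\|\lambda^{3/10}\|P_\lambda w\|_5\|_{\ell^5}$, by \eqref{bern} and real interpolation between $L^5$ and $L^\infty$. We sum in $\ell^5$.
\end{proof}

Since $\|u^5\|_{L^1L^2}=\|u\|^5_{L^5L^{10}}$, the usual fixed point argument gives uniqueness and a solution on a maximal interval $[0,T)$. If $T<\infty$, then $\|u\|_{L^5([0,T),L^{10})}=\infty$. We assume $T<\infty$ and seek a contradiction. Let $e=\frac12u_t^2+\frac12|\nabla u|^2+\frac16u^6$.

\begin{lemma}\label{noconc}
The energy $\int e\,dx$ is conserved. For every $\epsilon>0$ there are $r>0$ and $t_0<T$ such that $\|u(t)\|_{L^6(B(x,r))}\le\epsilon$ for all $x\in\R^3$ and $t\in[t_0,T)$.
\end{lemma}
\begin{proof}
We first derive three identities on $(0,T)\times\R^3$:
\begin{align*}
\partial_te&=\dv(u_t\nabla u),\\
\partial_t(uu_t)&=\dv(u\nabla u)+u_t^2-|\nabla u|^2-u^6,\\
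\partial_t(u_t\nabla u)&=\Div(\nabla u\otimes\nabla u)-\nabla(e-u_t^2)-m.
\end{align*}
The functions $\mathbf 1_{[0,N]}(\sqrt{-\Delta_D})u$ take values in the domain of $\Delta_D$. They solve linear wave equations whose sources tend to $-u^5$ in $L^1_{loc}L^2$, and they converge in the energy space. Passing to the limit gives the first two identities, and the third with $m$ the limit of the distributions of Lemma \ref{sign}. The sign property passes to the limit, so $m$ is a measure with $|m|\lesssim Z_0\cdot m$. Testing the third identity against $Z_0$ times a cutoff in time shows that $m$ has finite mass on $(0,T)\times\R^3$.

The first identity gives conservation of energy. It also shows that the energy in $B(x_0,R-t)$, and the energy outside $B(0,R+t)$, are nonincreasing. So the energy is uniformly small near spatial infinity. By compactness it suffices to prove the lemma near a single point $x_0$. Translate $(T,x_0)$ to the origin, so that $t<0$.

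Let $\mathcal E_r(t)$ be the energy in $B(0,|t|+r)$. For $t_1\le t<0$, monotonicity gives
\[
\mathcal E_r(t)-\mathcal E_0(t)\le\big[\mathcal E_r(t_1)-\mathcal E_0(t_1)\big]+\big[\mathcal E_0(t_1)-\mathcal E_0(0^-)\big].
\]
Choosing first $t_1$ and then $r$, we see that
\begin{equation}\label{ann}
\int_{|t|\le|x|\le|t|+r}e\,dx\to0\qquad\text{as }(t,r)\to(0,0).
\end{equation}
It remains to show that $\int_{|x|\le|t|}u^6\to0$. We use the dilation identity, as in \cite{ShS}. Let $\Lambda=te+(x\cdot\nabla u+u)u_t$. The three identities give
\[
\partial_t\Lambda=\dv\Xi-\tfrac13u^6-x\cdot m,\qquad\Xi=(tu_t+x\cdot\nabla u+u)\nabla u-x(e-u_t^2).
\]
Take $0\le\chi\in C_0^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and let $\chi_t=\chi(x/|t|)$ and $\mathcal M(t)=\int\chi_t\Lambda\,dx$. Then $\mathcal M(t)=O(|t|)$. Derivatives of $\chi_t$ are supported in $|t|\le|x|\le2|t|$. On that annulus the integral of $e+u^2/t^2$ tends to zero, by \eqref{ann} and H\"older's inequality. Moreover $|x|\le2|t|$ on the support of $\chi_t$, and $|m|((t,0)\times\R^3)\to0$. Integrating from $t$ to $0$, we find
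\[
\mathcal M(t)=\frac13\int_t^0\!\!\int\chi_su^6\,dx\,ds+o(|t|)\ge o(|t|).
\]
On the other hand,
\[
|(x\cdot\nabla u+u)u_t|\le\frac{|x|}2\Big(u_t^2+\Big|\nabla u+\frac{xu}{|x|^2}\Big|^2\Big),\qquad\int\chi_t\Big|\nabla u+\frac{xu}{|x|^2}\Big|^2=\int\chi_t|\nabla u|^2+o(1),
\]
where we integrated by parts and used $\dv(x/|x|^2)=|x|^{-2}$. Hence $\mathcal M(t)\le-\frac{|t|}6\int\chi_tu^6+o(|t|)$. The two bounds on $\mathcal M$ give $\int\chi_tu^6\to0$.
\end{proof}

\begin{lemma}\label{nonlin}
Let $v\in H^1_0(\Omega)\cap L^{10}$ satisfy $\|v\|_{H^1}\le M$ and $\sup_x\|v\|_{L^6(B(x,r))}\le\epsilon$. Then
\[
\|v^5\|_{\mathcal B}\le C_M\epsilon^{1/5}\|v\|_{10}^4+C_{M,r}.
\]
\end{lemma}
\begin{proof}
Let $F=v^5$ and $\tau_hF=F(\cdot+h)-F$. By \eqref{bern}, $\|P_1F\|_{5/4}\lesssim\|F\|_{6/5}\lesssim M^5$. We claim that for $\lambda\ge2$
\begin{equation}\label{diff}
\|P_\lambda F\|_{5/4}\lesssim\int_{\R^3}G_{C\lambda^{-2}}(h)\|\tau_hF\|_{5/4}\,dh.
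\end{equation}
By \eqref{bern} it suffices to bound $(1-e^{t\Delta_D})F$ for $t=\lambda^{-2}$. If $p_t$ is the Dirichlet heat kernel, this function equals
\[
\int_\Omega p_t(x,y)\big(F(x)-F(y)\big)dy+F(x)\Big(1-\int_\Omega p_t(x,y)\,dy\Big).
\]
We have $p_t(x,y)\le G_t(x-y)$. The last factor is the probability that Brownian motion leaves $\Omega$ before time $t$, and is $O(e^{-c\,\mathrm{dist}(x,\partial\Omega)^2/t})$. Since $\partial\Omega$ is Lipschitz, it is therefore $\lesssim\int_{\R^3\setminus\Omega}G_{Ct}(x-y)\,dy$. As $F=0$ outside $\Omega$, \eqref{diff} follows.

Decompose $v=v^\flat+\sum_{\mu>1/r}v_\mu$ using Littlewood--Paley projections on $\R^3$. The hypothesis gives $\|v_\mu\|_\infty\lesssim\epsilon\mu^{1/2}$, and $\|v_\mu\|_2=c_\mu/\mu$ with $\|c_\mu\|_{\ell^2}\lesssim M$. Hence $\|v_\mu\|_{5/2}\lesssim\epsilon^{1/5}c_\mu^{4/5}\mu^{-7/10}$. By H\"older's inequality,
\[
\|\tau_hF\|_{5/4}\lesssim\|v\|_{10}^4\sum_{\mu>1/r}\min(1,\mu|h|)\|v_\mu\|_{5/2}+\|v\|_6^4\|\tau_hv^\flat\|_{15/2}.
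\]
The last term is at most $C_{M,r}|h|$. We insert this in \eqref{diff} and apply Young's inequality in $\ell^5$.
\end{proof}

By conservation of energy, $\|u(t)\|_{H^1}+\|u_t(t)\|_2\le M$ on $[0,T)$ for some $M$. For $t_1$ close to $T$, let $y(t)=\|u\|_{L^5([t_1,t],L^{10})}$. The three lemmas give
\[
y(t)\le C_0+C_0\epsilon^{1/5}y(t)^4+C_\epsilon(T-t_1)^{4/5},
\]
where $C_0$ depends only on $M$ and $\Omega$. Choose $\epsilon$ with $\epsilon^{1/5}(3C_0)^4<1$, and then $t_1$ so that the last term is less than $C_0$. Since $y$ is continuous and $y(t_1)=0$, we get $y\le3C_0$ on $[t_1,T)$. This contradicts $T<\infty$. Negative times follow by time reversal, and Theorem \ref{thm4} is proved.

\end{document}
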